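\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\p{\partial}
\def\n{\nabla}
\def\la{\langle}
\def\ra{\rangle}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\N{\mathcal N}
\def\t{\mathfrak t}
\def\Id{\mathrm{Id}}
\def\tr{\operatorname{tr}}
\def\Var{\operatorname{Var}}

\begin{document}

\title[The Li-Yau quantity and collapsed Ricci flows]{Quantization of the Li-Yau quantity and the dimension of collapsed limits of Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

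\begin{abstract}
We prove that on every closed Ricci flow the heat kernel average of the Li-Yau quantity is quantized. Once it exceeds $j-1$ on a set of definite measure, its mean is at least $j$ at all smaller scales, up to a summable error. No bound on curvature, volume or entropy is assumed. As an application, every $\F$-limit of closed $n$-dimensional Ricci flows, collapsed or not, has a well defined integer dimension $k$. The tangent flow at almost every point is the static $\R^k$, with one and the same $k$ for all places and times, and the limit is parabolically rectifiable. Moreover $k=n$ exactly when the sequence does not collapse. This carries theorems of Cheeger-Colding and Colding-Naber over to arbitrary closed Ricci flows.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a complete Riemannian manifold with $Ric\ge0$. By the theorem of Li and Yau \cite{LY}, each positive solution of the heat equation $\p_tu=\Delta u$ obeys
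\be\label{LY}
\frac{|\n u|^2}{u^2}-\frac{\p_tu}{u}\le\frac n{2t}.
\ee
Estimates of this type are among the tools behind the structure theory of limits of manifolds with a lower Ricci bound. Cheeger and Colding \cite{CC1,CC3} showed that such a limit is rectifiable and has Euclidean tangent cones almost everywhere. They conjectured that the dimension of these cones is constant, and this was proved by Colding and Naber \cite{CN}. These results need no lower bound on the volume. They were extended to RCD spaces in \cite{MN,BS}; see also \cite{BPS}.

Zhang and Zhu \cite{ZZ} found Li-Yau bounds in two situations where the Ricci curvature has no lower bound. One is a fixed metric satisfying an integral condition. The other is a closed solution of the Ricci flow
\be\label{RF}
\p_tg=-2Ric
\ee
with bounded scalar curvature $R$. They used the first bound to extend the parabolic approximation of distance functions from \cite{CN}, with applications to the K\"ahler-Ricci flow in mind. The question behind their work is how much of the theory of Cheeger, Colding and Naber survives without a Ricci bound.

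For a fixed metric this is now well understood. Rose \cite{Ro} and Carron \cite{Ca} proved Li-Yau bounds when the negative part of the Ricci curvature is small in the Kato class. Carron, Mondello and Tewodrose \cite{CMT} showed that the corresponding limits are bi-Lipschitz to RCD spaces, hence rectifiable and of constant dimension. See \cite{BRRT} for a recent nonsmooth version.

For the Ricci flow, a structure theory was first built under a scalar curvature bound \cite{BZ,CW,Ba1}. Bamler \cite{Ba2,Ba3,Ba4} then removed all curvature assumptions. He proved that every sequence of pointed closed Ricci flows has a subsequential limit, called an $\F$-limit, which is a metric flow. If the Nash entropies are bounded from below, this limit is smooth outside a set of parabolic codimension four. Fang and Li \cite{FL} refined this theory. All of these structure theorems assume noncollapsing.

That assumption holds near a finite time singularity of a closed flow. In general it fails for blow-downs of immortal flows and for degenerating families of flows. Such collapsed sequences have been studied under a sectional curvature bound \cite{Lo}, and their distance distortion has been studied under a scalar curvature bound \cite{Hu}. As far as we know, it has not been shown that a collapsed $\F$-limit is rectifiable or has a dimension, even when the scalar curvature is bounded.

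The goal of this paper is to prove both facts, with no curvature condition. They follow from a new estimate for the left side of \eqref{LY}.

Let $g(t)$, $t\in[-1,0]$, solve \eqref{RF} on a closed connected $n$-manifold $M$. Write $K(x,t;y,s)$ for the heat kernel and $d\nu_{x,t;s}=K(x,t;\cdot,s)\,dg(s)$ for the conjugate heat kernel measure. With $s=t-\tau$ and all derivatives taken in $(x,t)$, put
\[
A_\tau(x,t)=2\tau\int_M d\log K\otimes d\log K\;d\nu_{x,t;s},\qquad
Q_\tau(x,t)=2\tau\int_M\Big(\frac{|\n K|^2}{K^2}-\frac{\p_tK}{K}\Big)d\nu_{x,t;s}.
\]
The term with $\p_tK$ integrates to zero, so $Q_\tau=\tr A_\tau$. The tensor $A_\tau/2\tau$ is the Fisher information metric of the heat kernel, a relative of the pullback metrics of \cite{BBG}. It is known that $0\le A_\tau\le g$ \cite{Ba2}. Thus $Q_\tau\le n$, which says that \eqref{LY} holds on average on every Ricci flow. We denote the eigenvalues of $A_\tau$ by
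\[
1\ge\lambda_1^\tau\ge\dots\ge\lambda_n^\tau\ge\lambda_{n+1}^\tau:=0.
\]
Fix $x_0\in M$, and set $\mu_t=\nu_{x_0,0;t}$, $d\mu=d\mu_t\,dt$ and $I_\theta=[-1+\theta,-\theta]$.

\begin{theorem}\label{thmQ}
Let $0<\theta\le\frac14$, $\delta>0$ and $j\in\{1,\dots,n\}$. Suppose that
\be\label{hyp}
\int_{M\times I_\theta}\lambda_j^\theta\,d\mu\ge\delta.
\ee
Then there is a constant $C=C(n,\theta,\delta)$ such that, for every $\tau\in(0,\theta/4)$,
\be\label{quant}
\int_\tau^{\theta/4}\Big(\int_{M\times I_\theta}(j-Q_\sigma)\,d\mu\Big)\frac{d\sigma}{\sigma}\le C.
\ee
\end{theorem}

\begin{remark}
Since $n\lambda_j^\theta\ge Q_\theta-(j-1)$, condition \eqref{hyp} holds whenever $Q_\theta$ exceeds $j-1$ by a definite amount on a set of definite measure. That set may be small, while \eqref{quant} concerns all of $M\times I_\theta$. There is no lower bound in \eqref{quant}, because further directions may appear at smaller scales. Thin flat tori show this.
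\end{remark}

The case $j=n$ gives a noncollapsing theorem whose hypothesis is checked at a single point. Recall the pointed Nash entropy
\[
\N_{x,t}(\tau)=H_\tau(x,t)-\frac n2\log(4\pi e\tau),\qquad
H_\tau(x,t)=-\int_M\log K(x,t;\cdot,t-\tau)\,d\nu_{x,t;t-\tau}.
\]

\begin{corollary}\label{corN}
If $Q_\tau(x,t)\ge n-1+\delta$ for some $\delta\in(0,1]$, then $\N_{x,t}(\tau/2)\ge-C(n,\delta)$.
\end{corollary}

The threshold $n-1$ is sharp, as one sees from the product of a short circle and a large flat torus.

Next we turn to limits. A metric flow $\X$ has a time function $\t$, complete separable time slices $(\X_t,d_t)$, and probability measures $\nu_{x;s}$ on $\X_s$ for $s\le\t(x)$. A tangent flow at $x$ is an $\F$-limit of parabolic blow-ups of $(\X,(\nu_{x;s}))$. The facts that we need from \cite{Ba3} are stated in section 4.

Let $x,y\in\X$, and let $t$ be the later of their times. Define $d^*(x,y)$ to be the infimum of all $r\ge|\t(x)-\t(y)|^{1/2}$ for which either $t-r^2\le-1$ or
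\[
W_1(\nu_{x;t-r^2},\nu_{y;t-r^2})\le r,
\]
where $W_1$ is the Wasserstein distance. This pseudo-distance is the one associated with Bamler's $P^*$-parabolic neighborhoods; compare \cite{FL}.

\begin{theorem}\label{thmS}
Let $(M_i,g_i(t),x_i)$, $t\in[-1,0]$, be pointed closed connected $n$-dimensional Ricci flows, and let $(\X,(\mu_t))$ be their $\F$-limit. There are an integer $k\in\{0,\dots,n\}$ and a set $\mathcal R\subset\X$, with $\mu_t(\X_t\setminus\mathcal R)=0$ for almost every $t$, such that the following hold.

(1) At every point of $\mathcal R$ the tangent flow is unique and is the static Euclidean flow on $\R^k$.

(2) $\mathcal R$ is a countable union of sets $E$, each carrying a map $u:E\to\R^k$ and a constant $C_E$ with
\[
C_E^{-1}d^*(x,y)\le|u(x)-u(y)|+|\t(x)-\t(y)|^{1/2}\le C_E\,d^*(x,y),\qquad x,y\in E.
\]
For almost every $t$, the measure $u_*(\mu_t|_{E\cap\X_t})$ is absolutely continuous with respect to Lebesgue measure.

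(3) Along a subsequence, for every $\theta\in(0,\frac14]$,
\[
\sup_{0<\tau<\theta/4}\ \limsup_{i\to\infty}\int_\tau^{\theta/4}\int_{M_i\times I_\theta}|Q_\sigma-k|\,d\mu^i\,\frac{d\sigma}\sigma<\infty.
\]

(4) $k=n$ if and only if $\inf_i\N_{x_i,0}(\frac12)>-\infty$.
\end{theorem}

\begin{remark}
By rescaling and exhausting the time interval, the theorem applies to ancient limits and to blow-downs of immortal flows. Flat tori show that every $k$ occurs. Part (4) is the analogue of the fact that a Ricci limit space has full dimension only if the sequence is noncollapsed \cite{CC1}. In particular, the theory of \cite{Ba4} applies as soon as the limit is $n$-dimensional on a set of positive measure.
\end{remark}

\begin{remark}
The equation \eqref{RF} is needed, although Bamler's compactness theorem holds for all super Ricci flows. On a two-torus, $dx^2+f(t)^2dy^2$ is a super Ricci flow whenever $f$ is nondecreasing, and limits of such flows can change dimension in time. Note also that we do not prove a pointwise Li-Yau bound, and that we show nothing about the size of $\X\setminus\mathcal R$ beyond its having measure zero.
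\end{remark}

The paper is organized as follows. In section 2 we study the entropy $H_\tau$. The known bound $|\n H_\tau|\le C\tau^{-1/2}$ blows up as $\tau\to0$. The main point is that the derivatives of $H_\tau$ in time, and along a gradient field $\n w$, are bounded independently of $\tau$ by averages of $|Ric|$ and of second derivatives of $w$. This replaces the estimates along geodesics in \cite{CN}. The computation is a relative of the commutator estimate of Ambrosio and Trevisan \cite{AT}, and the idea of comparing small balls by moving them along a regular vector field comes from \cite{CN,BS}.

In section 3 we combine this bound with the Cram\'er-Rao inequality to prove Theorem \ref{thmQ} and Corollary \ref{corN}. In section 4 we prove Theorem \ref{thmS}. As in \cite{CC3,BPS,Ba4}, the charts are almost splitting maps. In the absence of a doubling measure, we identify the tangent flows by the equality case of the data processing inequality.

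\section{Gradient bounds for the entropy}

In this section and the next, $g(t)$, $t\in[-1,0]$, is a closed connected Ricci flow. Constants $C$ depend only on $n$ unless stated otherwise. We put $\Box=\p_t-\Delta$ and call $u$ caloric if $\Box u=0$. For a function $\phi$ on $M$ and a function $F$ on space-time, write
\[
P_{s,t}\phi(x)=\int\phi\,d\nu_{x,t;s},\qquad T_\sigma F(x,t)=\int F(\cdot,t-\sigma)\,d\nu_{x,t;t-\sigma}.
\]
Then $\frac d{ds}\int F\,d\nu_{x,t;s}=\int\Box F\,d\nu_{x,t;s}$ and $\int T_\sigma F\,d\mu_t=\int F\,d\mu_{t-\sigma}$.

For caloric $u$ and any smooth $w$, Bochner's formula and \eqref{RF} give
\be\label{boch}
\Box\la\n w,\n u\ra=\la\n\Box w,\n u\ra-2\la\n^2w,\n^2u\ra,\qquad
\Box\Delta u=2\la Ric,\n^2u\ra.
\ee
Hence $|\n u|^2$ is a subsolution and $T_\sigma|\n u|^2$ is nondecreasing in $\sigma$. Since $\Box u^2=-2|\n u|^2$, we get
\be\label{poin}
2\sigma|\n u|^2\le\Var_{\nu_{x,t;t-\sigma}}(u)=2\int_0^\sigma T_{\sigma'}|\n u|^2\,d\sigma'\le2\sigma\,T_\sigma|\n u|^2 .
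\ee
The last inequality is the Poincar\'e inequality of \cite{HN}.

For $v\in T_xM$ we have $\p_vP_{s,t}\phi=\int\phi\,\p_v\log K\,d\nu_{x,t;s}$, and $\p_v\log K$ has mean zero. Therefore, with $s=t-\tau$,
\[
\frac{A_\tau(v,v)}{2\tau}=\sup_\phi\frac{(\p_vP_{s,t}\phi)^2}{\Var_{\nu_{x,t;s}}(\phi)}.
\]
By \eqref{poin} this gives $A_\tau\le g$. Replacing $\phi$ by $P_{s,s'}\phi$, $s<s'<t$, keeps the numerator and does not increase the variance. So
\be\label{mono}
A_\tau/\tau\ \text{ and }\ \lambda_j^\tau/\tau\ \text{ are nonincreasing in }\tau.
\ee

We also use the following known facts. None of them involves an entropy bound.

(i) $\Box R=2|Ric|^2$, and $R\ge-\frac n{2(t+1)}$.

(ii) (\cite{Pe}) Let $h=\log K(x,t;\cdot,\cdot)$ and $\mathcal F(s)=\int(|\n h|^2+R)\,d\nu_{x,t;s}$. Then
\[
\mathcal F'(s)=2\int|Ric-\n^2h|^2d\nu_{x,t;s},\qquad \mathcal F(s)\le\frac n{2(t-s)},\qquad \p_\tau H_\tau(x,t)=\mathcal F(t-\tau).
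\]
In particular $\N_{x,t}(\tau)$ is nonincreasing in $\tau$.

(iii) (\cite{Ba2}) With $\nu=\nu_{x,t;s}$, one has $\int|\n_x\log K|^4d\nu\le C(t-s)^{-2}$ and $\iint d_s^2\,d\nu\,d\nu\le C(t-s)$. The $W_1$-distance between two conjugate heat kernel measures is nondecreasing in $s$.

(iv) (\cite{Zh}) If $0<v\le1$ is caloric on $M\times(s,t]$, then $\sqrt{\log(1/v(\cdot,t))}$ is $(t-s)^{-1/2}$-Lipschitz.

\begin{lemma}\label{lemint}
Let $h=\log K(x,t;\cdot,\cdot)$, and suppose $R\ge-\Lambda$ on $M\times[s_0,t]$, where $\Lambda\ge0$. For $s_0\le s<t$,
\[
\int|\n h|^2d\nu_{x,t;s}+\int_{s_0}^s\!\int\big(|Ric|^2+|\n^2h|^2+|\n h|^4\big)\,d\nu_{x,t;s'}\,ds'\le C\Big(\frac1{t-s}+\Lambda\Big).
\]
\end{lemma}

\proof
Both $\int R\,d\nu_{x,t;s}$ and $\mathcal F(s)$ lie between $-\Lambda$ and $\frac n{2(t-s)}$. This bounds the first term. Integrating their derivatives bounds the terms with $Ric$ and $\n^2h$. Finally, integration by parts gives
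\[
\int|\n h|^4d\nu=-\int\big(|\n h|^2\Delta h+2\n^2h(\n h,\n h)\big)d\nu,
\]
so $\int|\n h|^4d\nu\le C\int|\n^2h|^2d\nu$. \qed
\medskip

It is convenient to average over comparable scales. Put
\[
\bar H_\tau=\frac1\tau\int_\tau^{2\tau}H_\rho\,d\rho,\qquad
\mathcal M_\tau F=\int_0^{2\tau}\frac{T_\sigma F}{\sqrt{\sigma\tau}}\,d\sigma.
\]
The weight in $\mathcal M_\tau$ has total mass $2\sqrt2$ and is at least $1/(2\tau)$. Below, $\p_tH_\rho$ is taken with $\rho$ fixed.

\begin{proposition}\label{propH}
Suppose $3\tau\le t+1$ and $\tau\le\rho\le2\tau$. Then at $(x,t)$,
\begin{gather}
|\n H_\rho|^2\le C/\tau,\qquad|\bar H_\tau-H_\tau|\le C,\label{H0}\\
|\p_tH_\rho|^2\le C\,T_\rho|Ric|^2+C\,\mathcal M_\tau|Ric|^2,\qquad
|\p_t\bar H_\tau|^2\le C\,\mathcal M_\tau|Ric|^2.\label{H1}
\end{gather}
For every smooth function $w$ on $M\times[t-2\tau,t]$,
\be\label{H2}
\la\n w,\n\bar H_\tau\ra^2\le C\,\mathcal M_\tau\big(|\n^2w|^2+|\Box w|^2\big).
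\ee
\end{proposition}

\proof
Write $s=t-\rho$, $\nu_{s'}=\nu_{x,t;s'}$ and $h=\log K(x,t;\cdot,\cdot)$. On $[t-2\tau,t]$ we have $R\ge-n/(2\tau)$. Hence $|\p_\rho H_\rho|\le C/\tau$ by (ii), which gives the second bound in \eqref{H0}.

Let $f$ be the caloric function on $[s,t]$ with $f(\cdot,s)=-h(\cdot,s)$. By \eqref{boch} and Lemma \ref{lemint},
\be\label{fbound}
|\n f|^2(x,t)+2\int_s^t\!\int|\n^2f|^2d\nu_{s'}ds'=\int|\n h|^2d\nu_s\le\frac C\tau.
\ee
Differentiate $-\int K\log K\,dg(s)$ in $(x,t)$, keeping $s$ fixed. As $\int K\,dg(s)=1$, the first derivatives at $(x,t)$ agree with those of $f$. In particular $\n H_\rho=\n f$ at $(x,t)$, which proves \eqref{H0}.

The derivative in $s$ is $-\mathcal F(s)=-\int(\Delta f+R)\,d\nu_s$. Adding the derivatives in $t$ and $s$, and using \eqref{boch}, we obtain
\[
\p_tH_\rho=\Delta f(x,t)-\int\Delta f\,d\nu_s-\int R\,d\nu_s
=2\int_s^t\!\int\la Ric,\n^2f\ra\,d\nu_{s'}ds'-\int R\,d\nu_s.
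\]
Now \eqref{fbound} and the Cauchy-Schwarz inequality give the first bound in \eqref{H1}. The second follows by averaging in $\rho$.

For \eqref{H2}, note that $\int\la\n w,\n f\ra\,d\nu_s=\int\Delta w\,d\nu_s$. We integrate the first identity in \eqref{boch}, and then integrate by parts in the term containing $\n\Box w$. The result is
\be\label{comm}
\la\n w,\n H_\rho\ra=\int\Delta w\,d\nu_s-\int_s^t\!\int\Big(2\la\n^2w,\n^2f\ra+\Box w\,\Delta f+\Box w\,\la\n f,\n h\ra\Big)d\nu_{s'}ds'.
\ee
After averaging in $\rho$, all terms but the last are bounded as in \eqref{H2}, by \eqref{fbound}.

For the last term, put $q(\sigma)=\|\n h\|_{L^4(\nu_{t-\sigma})}$. Lemma \ref{lemint} gives $\int_r^{2\tau}q^4\le C/r$ for $0<r<2\tau$. Summing over dyadic intervals, we get
\[
\int_0^{2\tau}\sigma^{1/2}q(\sigma)^2d\sigma\le C\tau^{1/2},\qquad\frac1\tau\int_\tau^{2\tau}q(\rho)\,d\rho\le C\tau^{-1/2}.
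\]
Since $|\n f|^4$ is a subsolution, $\|\n f\|_{L^4(\nu_{s'})}\le q(\rho)$ for $s\le s'\le t$. So the last term of \eqref{comm} is at most
\[
q(\rho)\int_0^{2\tau}\big(T_\sigma|\Box w|^2\big)^{1/2}q(\sigma)\,d\sigma\le Cq(\rho)\,\tau^{1/2}\big(\mathcal M_\tau|\Box w|^2\big)^{1/2}.
\]
Averaging in $\rho$ completes the proof. \qed
\medskip

We now integrate these bounds. Call a function $\chi$ on $M\times I_\theta$ \emph{admissible} if it is bounded and measurable, is Lipschitz on each time slice, and satisfies
\[
\int_{M\times I_\theta}\chi\,d\mu=0,\qquad\|\chi\|^2:=\int_{M\times I_\theta}(\chi^2+|\n\chi|^2)\,d\mu<\infty.
\]
The next result says that, in a weak norm, $H_\tau$ stays within a bounded distance of a constant as $\tau\to0$.

\begin{proposition}\label{proposc}
If $\chi$ is admissible and $0<\tau\le\theta/4$, then
\[
\Big|\int_{M\times I_\theta}\chi H_\tau\,d\mu\Big|\le C(n,\theta)\|\chi\|.
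\]
\end{proposition}

\proof
In this proof the constants may depend on $\theta$. By \eqref{H0} it is enough to treat $\bar H=\bar H_\tau$.

Let $h_0=\log K(x_0,0;\cdot,\cdot)$ and $D=\p_t+\n h_0\cdot\n$. We have $\Box h_0=R-2\Delta h_0-|\n h_0|^2$. Apply \eqref{H1}, and \eqref{H2} with $w=h_0$. Since $-1+\theta-2\tau\ge-1+\theta/2$, Lemma \ref{lemint} yields
\be\label{DH}
\int_{-1+\theta}^{-r}\int|D\bar H|^2\,d\mu_t\,dt\le\frac Cr,\qquad0<r<1-\theta.
\ee
For a caloric function $u$, one integration by parts gives
\be\label{transport}
\frac d{dt}\int\bar Hu\,d\mu_t=\int\big(u\,D\bar H-\la\n u,\n\bar H\ra\big)\,d\mu_t.
\ee
Taking $u=1$ shows that $m(t)=\int\bar H\,d\mu_t$ oscillates by at most $C$ on $I_\theta$.

Now fix $t_1\in I_\theta$ and a Lipschitz function $\psi$ with $\int\psi\,d\mu_{t_1}=0$. Put $a=\|\n\psi\|_{L^2(\mu_{t_1})}$ and $u(\cdot,t)=P_{t_1,t}\psi$. Then $u(x_0,0)=0$. By \eqref{boch} and \eqref{poin},
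\[
\int|\n u|^2d\mu_t\le a^2,\qquad\int u^2d\mu_t\le2|t|a^2,\qquad\int_{t_1}^0\!\int|\n^2u|^2d\mu\le a^2.
\]
The second bound and \eqref{DH} show that the integral of $|u\,D\bar H|$ over the times in $[-2r,-r]\cap[t_1,0]$ is at most $Ca\sqrt r$. Summing dyadically, we get $\int_{t_1}^0\int|u\,D\bar H|\,d\mu\le Ca$.

To estimate $\la\n u,\n\bar H\ra$, use \eqref{H0} for $t\le t_1+2\tau$, and use \eqref{H2} with $w=u$ at later times. This gives $\int_{t_1}^0\int\la\n u,\n\bar H\ra^2d\mu\le Ca^2$.

Finally, $\int\bar Hu\,d\mu_t\to\bar H(x_0,0)u(x_0,0)=0$ as $t\to0$. Integrating \eqref{transport} over $[t_1,0]$, we conclude that
\be\label{slice}
\Big|\int\psi\bar H\,d\mu_{t_1}\Big|\le C\|\n\psi\|_{L^2(\mu_{t_1})}.
\ee
Let $\bar\chi(t)=\int\chi\,d\mu_t$. As $\int_{I_\theta}\bar\chi\,dt=0$, we have
\[
\int\chi\bar H\,d\mu=\int(\chi-\bar\chi(t))\bar H\,d\mu+\int_{I_\theta}\bar\chi(t)\big(m(t)-m(-\tfrac12)\big)dt.
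\]
The first term is bounded by \eqref{slice}, and the second by the oscillation of $m$. \qed

\section{Quantization of the Li-Yau quantity}

The entropy is tied to $Q_\tau$ by the formula $\Box(-K\log K)=|\n K|^2/K$. For fixed $s$, it says that $H_{t-s}(x,t)$ satisfies
\be\label{boxH}
\Box\big(H_{t-s}\big)=\frac{Q_{t-s}}{2(t-s)}.
\ee
With the scale fixed in place of $s$, this reads
\be\label{scaleH}
\frac{Q_\sigma}{2\sigma}=\p_\sigma H_\sigma+\p_tH_\sigma-\Delta H_\sigma.
\ee
We need two lemmas before proving Theorem \ref{thmQ}.

\begin{lemma}\label{lemdec}
If $\chi$ is admissible and $0<\tau<\theta/4$, then
\[
\Big|\int_\tau^{\theta/4}\int_{M\times I_\theta}\chi\,Q_\sigma\,d\mu\,\frac{d\sigma}\sigma\Big|\le C(n,\theta)\|\chi\|.
\]
\end{lemma}

\proof
Multiply \eqref{scaleH} by $\chi$ and integrate. The first term on the right gives $\int\chi(H_{\theta/4}-H_\tau)\,d\mu$, which is bounded by Proposition \ref{proposc}. By \eqref{H1} and Lemma \ref{lemint}, $|\int\chi\,\p_tH_\sigma\,d\mu|\le C\|\chi\|$. By \eqref{H0} and Lemma \ref{lemint},
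\[
\Big|\int\chi\,\Delta H_\sigma\,d\mu\Big|=\Big|\int\la\n H_\sigma,\n\chi+\chi\n h_0\ra\,d\mu\Big|\le C\sigma^{-1/2}\|\chi\|.
\]
The last two bounds are integrable in $\sigma$ near $0$. \qed
\medskip

The second lemma is a form of the Cram\'er-Rao inequality.

\begin{lemma}\label{lemCR}
If $u$ is caloric on $M\times[t-\sigma,t]$, then at time $t$,
\[
(g-A_\sigma)(\n u,\n u)\le T_\sigma|\n u|^2-|\n u|^2.
\]
\end{lemma}

\proof
Let $v=\n u(x,t)$ and $\nu=\nu_{x,t;t-\sigma}$. Then
\[
0\le\int\big(2\sigma\,\p_v\log K-u(\cdot,t-\sigma)+u(x,t)\big)^2d\nu=2\sigma A_\sigma(v,v)-4\sigma|v|^2+\Var_\nu(u).
\]
Now apply the last inequality in \eqref{poin}. \qed
\medskip

\noindent{\bf Proof of Theorem \ref{thmQ}:}
We construct a weight $\chi$ such that \eqref{quant} holds with $\chi\,d\mu$ in place of $d\mu$. Then we remove the weight by Lemma \ref{lemdec}.
\medskip

\noindent{\it Step 1. A caloric map of rank $j$.}

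Divide $I_\theta$ into intervals of equal length $\eta\le\theta/8$, where $\eta=\eta(n,\theta,\delta)$ is chosen below. On one of them, say $[a,a+\eta]$, we have $\int_a^{a+\eta}\int\lambda_j^\theta\,d\mu\ge\delta\eta$.

Let $s=a-\theta/2$, and consider the map
\[
\Phi(x,t)=2\sqrt{K(x,t;\cdot,s)}\in L^2(M,dg(s)).
\]
Scalar inequalities are applied to such maps for each value of the last variable and then integrated in that variable.

The pullback of the $L^2$ metric by $\Phi$ is $A_{t-s}/2(t-s)$. By \eqref{mono}, this is at least $A_\theta/2\theta$ for $t\in[a,a+\eta]$. Also $\Box\Phi=\frac12K^{-3/2}|\n K|^2$. So for $t\ge a-\eta$, fact (iii) gives
\[
|\n\Phi|^2\le2n/\theta,\qquad|\Box\Phi|\le C/\theta.
\]

Let $w$ be the caloric map which equals $\Phi$ at time $a-\eta$. Then $|\n w|^2\le2n/\theta$. By Duhamel's formula and the first inequality in \eqref{poin}, for $t\le a+\eta$,
\[
|\n\Phi-\n w|\le\int_{a-\eta}^t\frac{C}{\theta\sqrt{t-t'}}\,dt'\le\frac{C\sqrt\eta}\theta.
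\]

Let $S$ be the pullback of the $L^2$ metric by $w$. Define $\chi$ to be the $j$-th largest eigenvalue of $S$ for $t\in[a,a+\eta]$, and to be $0$ at other times. On $[a,a+\eta]$ we have
\[
\chi\ge\frac{\lambda_j^\theta}{2\theta}-C\sqrt\eta\,\theta^{-3/2}.
\]
Choosing $\eta$ small, we get
\be\label{mass}
\int\chi\,d\mu\ge\frac{\delta\eta}{4\theta}.
\ee
Moreover $0\le\chi\le2n/\theta$ and $|\n\chi|\le2|\n w||\n^2w|$. By \eqref{boch}, $\int_a^{a+\eta}\int|\n^2w|^2d\mu\le n/\theta$. Hence $\int(\chi^2+|\n\chi|^2)\,d\mu\le C(n,\theta)$.
\medskip

\noindent{\it Step 2. The weighted estimate.}

At each point, $S\ge\chi\Pi$, where $\Pi$ is the orthogonal projection onto some $j$-dimensional subspace. Since $0\le A_\sigma\le g$, Lemma \ref{lemCR} shows that, for $\sigma\le\eta$ and $t\in[a,a+\eta]$,
\[
\chi\,(j-Q_\sigma)\le\chi\la g-A_\sigma,\Pi\ra\le\la g-A_\sigma,S\ra\le T_\sigma|\n w|^2-|\n w|^2.
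\]
Put $e(t)=\int|\n w|^2d\mu_t$, so that $0\le e\le2n/\theta$. Then
\[
\int\chi\,(j-Q_\sigma)\,d\mu\le\int_a^{a+\eta}\big(e(t-\sigma)-e(t)\big)\,dt\le\frac{2n\sigma}\theta.
\]
For $\sigma\in[\eta,\theta/4]$ we use $j-Q_\sigma\le n$. It follows that
\be\label{weighted}
\int_\tau^{\theta/4}\int\chi\,(j-Q_\sigma)\,d\mu\,\frac{d\sigma}\sigma\le C(n,\theta,\delta).
\ee

\noindent{\it Step 3. Removing the weight.}

Let $c=|I_\theta|^{-1}\int\chi\,d\mu$. Then $\chi-c$ is admissible. By Lemma \ref{lemdec}, the left side of \eqref{weighted} changes by at most $C(n,\theta)$ when $\chi$ is replaced by $c$. By \eqref{mass}, $c$ has a positive lower bound depending only on $n,\theta,\delta$. This proves \eqref{quant}. \qed
\medskip

\noindent{\bf Proof of Corollary \ref{corN}:}
The Nash entropy tends to $0$ with the scale, uniformly on $M$. So \eqref{boxH} gives
\be\label{Nrep}
-\N_{x_0,0}(|s|)=\int_s^0\int(n-Q_{t-s})\,d\mu_t\,\frac{dt}{2(t-s)}.
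\ee
Suppose \eqref{hyp} holds with $j=n$. Average \eqref{Nrep} over $s\in[-\frac58,-\frac12]$. The integrand is nonnegative. The part with $t-s\le\theta/4$ is bounded by \eqref{quant}, and the rest is bounded trivially. By the monotonicity of $\N$,
\be\label{Nbound}
\text{\eqref{hyp} with $j=n$ implies }\ \N_{x_0,0}(\tfrac12)\ge-C(n,\theta,\delta).
\ee

To prove the corollary, rescale so that $(x,t)=(x_0,0)$ and $\tau=1$. For a positive caloric function $u$, one has $\Box(|\n u|^2/u)=-2u|\n^2\log u|^2\le0$. Hence $Q_{1+t}/(1+t)$ is a subsolution. Let $\theta=\delta/4n$. For $t\in[-2\theta,0]$ we get
\[
\int Q_{1+t}\,d\mu_t\ge(1+t)(n-1+\delta)\ge n-1+\frac\delta2.
\]
Thus $\int\lambda_n^{1+t}d\mu_t\ge\delta/2$, and \eqref{mono} gives $\int_{M\times I_\theta}\lambda_n^\theta\,d\mu\ge\theta^2\delta/2$. Now apply \eqref{Nbound}. \qed

\section{Applications to collapsed limits}

We begin with the facts on $\F$-convergence that will be used; see \cite[sections 5--7]{Ba3}. Let $(M_i,g_i(t),x_i)$ be pointed closed $n$-dimensional Ricci flows on $[-T_i,0]$, with $T_i\to T\in(0,\infty]$. Put $\mu^i_t=\nu_{x_i,0;t}$.

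A subsequence $\F$-converges, on compact time intervals, to a metric flow pair $(\X,(\mu_t))$ over $(-T,0)$ with $\operatorname{supp}\mu_t=\X_t$. Pairs that are isometric at almost every time have $\F$-distance zero, and we do not distinguish them. After passing to a further subsequence, there is a set $J\subset(-T,0)$ of full measure with the following properties. For $t\in J$, the slices $(M_i,g_i(t))$ and $\X_t$ embed isometrically in one complete separable space $Z_t$, and:

(F1) $\mu^i_t\to\mu_t$ in the $W_1$-distance of $Z_t$.

(F2) If $s<t$ lie in $J$ and $y_i\to x\in\X_t$ in $Z_t$, then $\nu_{y_i,t;s}\to\nu_{x;s}$ in the $W_1$-distance of $Z_s$.

(F3) For such $y_i$, the flows based at $(y_i,t)$ $\F$-converge to $(\X_{<t},(\nu_{x;s}))$.
\medskip

For a caloric map $u=(u_1,\dots,u_k)$, define the $k\times k$ matrices
\[
G=\big(\la\n u_a,\n u_b\ra\big),\qquad
G_\sigma(x,t)=\frac1{2\sigma}\operatorname{Cov}_{\nu_{x,t;t-\sigma}}(u)=\frac1\sigma\int_0^\sigma T_{\sigma'}G\,d\sigma'.
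\]
By \eqref{poin}, $G\le G_\sigma$ and $G_\sigma$ is nondecreasing in $\sigma$. Let $\gamma_{\xi,\sigma}$ denote the Gaussian measure on $\R^k$ with mean $\xi$ and covariance $2\sigma\,\Id$. The following criterion identifies Euclidean limits.

\begin{lemma}\label{lemE}
Let $(M_m,g_m(t),y_m)$ be pointed closed connected Ricci flows on $[-T_m,0]$ with $T_m\to\infty$, and write $\nu^m_t=\nu_{y_m,0;t}$. Let $u_m$ be caloric maps to $\R^k$ with $|\n u_m|\le L$ and $u_m(y_m,0)\to0$. Assume:

(a) $G_\sigma(y_m,0)\to\Id$ for every $\sigma>0$;

(b) $\int_t^0\int\lambda_{k+1}^{t'-s}\,d\nu^m_{t'}\,dt'\to0$ for all $s<t<0$.

\noindent Then $(u_m)_*\nu^m_s\to\gamma_{0,|s|}$ weakly, locally uniformly in $s<0$. If the flows $\F$-converge to $(\Y,(\nu_t))$, then $\Y$ is the static Euclidean flow on $\R^k$. Along a subsequence, $u_m$ converges to an isometry $u:\Y_t\to\R^k$ for almost every $t$.
\end{lemma}

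\proof
{\it Step 1. The maps send heat kernels to Gaussians.}

The matrix $T_\sigma G(y_m,0)$ is monotone in $\sigma$. So by (a) it tends to $\Id$ locally uniformly on $(0,\infty)$. By \eqref{boch}, $\int_{t_1}^{t_2}\int|\n^2u_m|^2d\nu^m_tdt\to0$ for $t_1<t_2<0$. We have $|\n G|\le2L|\n^2u_m|$, and $G$ is bounded. The Poincar\'e inequality in \eqref{poin} therefore gives
\be\label{Gid}
\int_s^0\!\int|G-\Id|\,d\nu^m_t\,dt\to0\qquad\text{for every }s<0.
\ee
For $\xi\in\R^k$, the function $E=\exp(\sqrt{-1}\,\xi\cdot u_m-|\xi|^2t)$ satisfies $\Box E=\la(G-\Id)\xi,\xi\ra E$. Hence
\be\label{char}
\int\big|P_{s,t}E(\cdot,s)-E(\cdot,t)\big|\,d\nu^m_t\to0,\qquad s<t\le0,
\ee
locally uniformly in $s$. The case $t=0$ is the first assertion.

Let $J$ and $Z_t$ be as in (F1) and (F2) for the limit $\Y$. Choose a sequence of times in $J$ tending to $-\infty$. At each such time $s$, extend $u_m(\cdot,s)$ to $Z_s$ with a uniform Lipschitz constant, and pass to a pointwise convergent subsequence. By (F2), $u_m$ then converges at every time of $J$ to a Lipschitz map $u:\Y_t\to\R^k$. By \eqref{char},
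\be\label{gauss}
u_*\nu_t=\gamma_{0,|t|},\qquad u_*\nu_{y;s}=\gamma_{u(y),t-s}\qquad(y\in\Y_t,\ s<t\text{ in }J).
\ee

\noindent{\it Step 2. The map $u$ is $1$-Lipschitz.}

Fix $t\in J$. By \eqref{Gid} there are $s_m\in[t-2,t-1]$ such that $v_m=P_{s_m,t}|G-\Id|$ satisfies $\int v_m\,d\nu^m_t\to0$. The functions $v_m$ are uniformly bounded. By (iv), they tend to $0$ uniformly on bounded subsets of $Z_t$. For a unit vector $\xi$ we have $|\n(\xi\cdot u_m)|^2\le1+v_m$ at time $t$. Integrating along minimizing geodesics proves the assertion.
\medskip

\noindent{\it Step 3. Every bounded Lipschitz function factors through $u$.}

Fix $s<t$ in $J$. Let $(Y,Y')$ be a random point of $\Y_t\times\Y_s$ with law $d\nu_t(y)\,d\nu_{y;s}(y')$, and define $(Y_m,Y'_m)$ on $M_m$ in the same way. Let $\mathrm I$ denote mutual information, that is, the relative entropy of the joint law with respect to the product of the marginals. By \eqref{boxH},
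\[
\mathrm I(Y_m;Y_m')=H_{|s|}(y_m,0)-\int H_{t-s}\,d\nu^m_t=\int_t^0\!\int Q_{t'-s}\,d\nu^m_{t'}\,\frac{dt'}{2(t'-s)}.
\]
The joint laws converge weakly by (F1) and (F2), and relative entropy is jointly lower semicontinuous. Since $Q_\sigma\le k+n\lambda^\sigma_{k+1}$, assumption (b) gives
\[
\mathrm I(Y;Y')\le\frac k2\log\frac{|s|}{t-s}.
\]
By \eqref{gauss}, the right side equals $\mathrm I(u(Y);u(Y'))$. So equality holds throughout the data processing inequality
\[
\mathrm I(u(Y);u(Y'))\le\mathrm I(Y;u(Y'))\le\mathrm I(Y;Y').
\]
As these numbers are finite, $Y$ and $Y'$ are conditionally independent given $u(Y')$.

Let $\psi$ be a bounded $1$-Lipschitz function on $\Y_s$. Extending it to $Z_s$ and passing to the limit in \eqref{poin}, we get
\be\label{varpsi}
\Var_{\nu_{y;s}}(\psi)\le2(t-s),\qquad y\in\Y_t.
\ee
Thus $\psi(Y')$ is within $\sqrt{2(t-s)}$ in $L^2$ of a function of $Y$. Condition on $Y'$ and use the conditional independence. We find that $\psi$ is within $\sqrt{2(t-s)}$ in $L^2(\nu_s)$ of a function of $u$. Letting $t\downarrow s$, we conclude that $\psi=\bar\psi\circ u$ almost everywhere, for a bounded measurable function $\bar\psi$ on $\R^k$.
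\medskip

\noindent{\it Step 4. The map $u$ is an isometry.}

By \eqref{gauss} and \eqref{varpsi}, $\Var_{\gamma_{\xi,t-s}}(\bar\psi)\le2(t-s)$ for almost every $\xi\in\R^k$, and hence for every $\xi$. The first inequality in \eqref{poin}, on $\R^k$, shows that $e^{(t-s)\Delta}\bar\psi$ is $1$-Lipschitz. Letting $t\downarrow s$, we may take $\bar\psi$ to be $1$-Lipschitz. Then $\psi=\bar\psi\circ u$ everywhere, by continuity.

Applying this to truncated distance functions gives $d_s(z,z')\le|u(z)-u(z')|$. By Step 2, $u$ is an isometric embedding. Its image is closed and has full Gaussian measure, so it is onto. By \eqref{gauss}, it identifies $\Y$ with the Euclidean flow. \qed
\medskip

\noindent{\bf Proof of Theorem \ref{thmS}:}
Pass to a subsequence for which (F1)--(F3) hold.
\medskip

\noindent{\it Step 1. The integer $k$.}

Let $k$ be the largest $j$ such that $\limsup_i\int_{M_i\times I_\theta}\lambda_j^\theta\,d\mu^i>0$ for some $\theta\in(0,\frac14]$. Put $k=0$ if there is no such $j$. By maximality and \eqref{mono},
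\be\label{upper}
\int_{-1+\rho}^0\int\lambda_{k+1}^\rho\,d\mu^i_t\,dt\to0\qquad\text{for every }\rho\in(0,1).
\ee
If $k\ge1$, pass to a subsequence on which \eqref{hyp} holds with $j=k$ and with fixed $\theta$ and $\delta$. By \eqref{mono}, it then holds for each smaller $\theta$, with some other $\delta$.

Both $|Q_\sigma-k|$ and $1-\lambda_k^\sigma$ are at most $k-Q_\sigma+2n\lambda_{k+1}^\sigma$. So Theorem \ref{thmQ} and \eqref{upper} give, for every $\theta$,
\be\label{carleson}
\limsup_{i\to\infty}\int_\tau^{\theta/4}\int_{M_i\times I_\theta}\big(|Q_\sigma-k|+1-\lambda_k^\sigma\big)\,d\mu^i\,\frac{d\sigma}\sigma\le C_\theta,
\ee
where $C_\theta$ does not depend on $\tau$. For $k=0$ we read $\lambda_0^\sigma=1$, and \eqref{upper} alone suffices. This proves (3).

The convergence \eqref{upper} survives a change of base point. Let $t\in J$ and $y_i\to x\in\X_t$. By \eqref{poin}, the functions $\int_{-1+\rho}^tP_{t',t}\lambda_{k+1}^\rho\,dt'$ are uniformly Lipschitz. They are nonnegative, and their $\mu^i_t$-integrals tend to $0$. Since $x\in\operatorname{supp}\mu_t$, it follows that
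\be\label{upper2}
\int_{-1+\rho}^t\int\lambda_{k+1}^\rho\,d\nu_{y_i,t;t'}\,dt'\to0\qquad\text{for every }\rho\in(0,1+t).
\ee

\noindent{\it Step 2. Charts and regular points.}

Choose a countable dense set $J_0\subset J$. For $s\in J_0$, choose a countable $\mathbb Q$-vector space of bounded Lipschitz functions on $Z_s$ that is dense in $L^2$ of every Borel probability measure. The $\mathbb Q$-algebra generated by $1$ and the truncated distances to a countable dense set will do.

Each $k$-tuple $\psi$ of these functions defines maps
\[
u(x)=\int\psi\,d\nu_{x;s}\ \text{ on }\X_{>s},\qquad u^i(\cdot,t)=P_{s,t}\psi\ \text{ on }M_i.
\]
Let $\mathcal U$ be the countable family of all such $u$. We have $|\n u^i|\le L(u):=\sqrt k\operatorname{Lip}\psi$. By (F2), $u^i(y_i,t)\to u(x)$ whenever $t\in J$ and $y_i\to x\in\X_t$.

For $t-\sigma\in J\cap(s,t)$, it follows that
\[
G^i_\sigma(y_i,t)\to G_\sigma(x):=\frac1{2\sigma}\operatorname{Cov}_{\nu_{x;t-\sigma}}(u).
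\]
So $G_\sigma(x)$ is monotone in $\sigma$, and $G(x):=\lim_{\sigma\downarrow0}G_\sigma(x)$ exists. Let $\mathcal R$ be the set of points $x$ with $\t(x)\in J$ such that $G(x)$ is positive definite for some $u\in\mathcal U$. If $k=0$, the last condition is empty.

Suppose $k\ge1$. We show that $\mathcal R$ has full measure. For $t\in I_\theta\cap J$ and $\tau<\theta/4$, let
\[
\Omega^i_t=\{y\in M_i:\lambda_k^\tau(y,t)\ge2\tau/\theta\}.
\]
Outside $\Omega^i_t$, \eqref{mono} gives $\lambda_k^\sigma\le\frac12$ for all $\sigma\in[\tau,\theta/4]$. By \eqref{carleson} and Fatou's lemma,
\[
\int_{I_\theta}\liminf_{i\to\infty}\mu^i_t(M_i\setminus\Omega_t^i)\,dt\le\frac{2C_\theta}{\log(\theta/4\tau)}.
\]
The right side tends to $0$ with $\tau$. By (F1), the set of subsequential limits of points $y_i\in\Omega^i_t$ has $\mu_t$-measure at least $\limsup_i\mu^i_t(\Omega^i_t)$. So it suffices to show that each such limit $x\in\X_t$ lies in $\mathcal R$.

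Let $e_1,\dots,e_k$ be orthonormal eigenvectors for the $k$ largest eigenvalues of $A_\tau(y_i,t)$. Put
\[
\phi_a=\frac{2\tau}{\lambda_a^\tau}\,\p_{e_a}\log K(y_i,t;\cdot,t-\tau).
\]
Then $\n P_{t-\tau,t}\phi_a(y_i)=e_a$. By \eqref{poin}, this gradient changes little if the data at a fixed earlier time change little in $L^2(\nu_{y_i,t;\cdot})$. We modify the data in two stages.

First, the $\phi_a$ are bounded in $L^4$ uniformly in $i$, by (iii). So we may truncate them at a large level independent of $i$.

Second, evolve the truncated functions to a time $s\in J_0\cap(t-\tau,t)$. There they are uniformly bounded and uniformly Lipschitz. After extension to $Z_s$, they subconverge pointwise. Approximate the limit in $L^2(\nu_{x;s})$ by a tuple $\psi$ from our countable space.

The resulting $u\in\mathcal U$ satisfies $G^i(y_i,t)\ge\frac14\Id$ along a subsequence. Since $G^i\le G^i_\sigma$, we get $G(x)\ge\frac14\Id$. Thus $x\in\mathcal R$.
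\medskip

\noindent{\it Step 3. Tangent flows.}

Let $x\in\mathcal R\cap\X_t$, with corresponding map $u$. Let $y_i\to x$, and let $r_m\to0$. Take the flow $M_{i(m)}$, based at $(y_{i(m)},t)$ and rescaled parabolically by $r_m^{-1}$. Equip it with the map
\[
u_m=r_m^{-1}G(x)^{-1/2}\big(u^{i(m)}-u(x)\big).
\]
Suppose $i(m)$ increases fast enough. Then these flows have the same $\F$-limits as the blow-ups of $\X$ at $x$ by $r_m^{-1}$, by (F3). They satisfy (a) of Lemma \ref{lemE} by the definition of $G(x)$ and the monotonicity of $G_\sigma$. They satisfy (b) by \eqref{upper2} and \eqref{mono}. So every such limit is $\R^k$, which proves (1).
\medskip

\noindent{\it Step 4. Bi-Lipschitz estimate.}

\begin{claim}\label{claimL}
For each $L$ there is $\delta>0$ with the following property. Let $u\in\mathcal U$ be defined on $\X_{>s}$, with $L(u)\le L$. Let $x,y$ be points with times in $J\cap(s+\sigma_0,0)$. Suppose that $|G_\sigma-\Id|\le\delta$ at both points, for all $\sigma\le\sigma_0$ for which $G_\sigma$ is defined. If $d^*(x,y)\le\delta\sqrt{\sigma_0}$, then
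\[
|u(x)-u(y)|+|\t(x)-\t(y)|^{1/2}\ge\delta\,d^*(x,y).
\]
\end{claim}

Suppose there are counterexamples with $\delta_m\to0$. In each, assume $\t(x)\ge\t(y)$, move $\t(x)$ to $0$, and rescale so that $d^*(x,y)=1$. Approximate as in Step 3. We obtain smooth flows $M_m$ with caloric maps $u_m$ and two base points, at times $0$ and $t_m\to0$. The hypotheses of Lemma \ref{lemE} hold at both base points. By the definition of $d^*$, their conjugate heat kernel measures $\alpha^m_s$ and $\beta^m_s$ satisfy
\be\label{sep}
W_1(\alpha^m_{-5},\beta^m_{-5})\le3,\qquad W_1(\alpha^m_{-1/5},\beta^m_{-1/5})\ge\tfrac13.
\ee
We may assume that the flows, based at the first point, converge to $\Y=\R^k$ as in Lemma \ref{lemE}.

Call a time $s<0$ \emph{good} if $W_1(\alpha^m_s,\beta^m_s)$ is bounded in $m$. We first show that if $s$ is good, then at all earlier times $\alpha^m-\beta^m\to0$, both in $W_1$ and in total variation.

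Let $s'<s$, and let $E_m\subset M_m$ be sets with $\alpha^m_{s'}(E_m)\to0$. By (iii), most of the mass of both $\alpha^m_s$ and $\beta^m_s$ lies in one ball of bounded radius. By (iv), $P_{s',s}1_{E_m}\to0$ uniformly on any such ball. Hence $\beta^m_{s'}(E_m)\to0$. The same holds along every subsequence.

It follows that, for almost every $s'<s$, the measures $\beta^m_{s'}$ are tight in $Z_{s'}$ and their weak limits are carried by $\Y_{s'}$. By Lemma \ref{lemE}, the isometry $u$ sends each such limit to $\gamma_{0,|s'|}$. So $\alpha^m_{s'}$ and $\beta^m_{s'}$ have the same weak limit. Their variances are bounded, so $W_1(\alpha^m_{s'},\beta^m_{s'})\to0$. At all earlier times, convergence in $W_1$ follows from (iii), and convergence in total variation follows from the first inequality in \eqref{poin}.

Next we go forward in time. As measures on the fixed manifold $M_m$, conjugate heat kernels satisfy $\p_s\nu_s=-(\Delta h+|\n h|^2)\nu_s$. So Lemma \ref{lemint} gives, for $s<s'<0$ and large $m$,
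\[
\|\alpha^m_s-\alpha^m_{s'}\|_{TV}+\|\beta^m_s-\beta^m_{s'}\|_{TV}\le C(n)\sqrt{(s'-s)/|s'|}.
\]
Hence there is $c=c(n)>0$ with the following property. If $\|\alpha^m_s-\beta^m_s\|_{TV}\to0$, then at time $s/(1+c)$ the two measures share at least half of their mass. By the variance bound in (iii), that time is good.

Starting from the good time $-5$ and alternating the two arguments, we find that every $s<0$ is good. Thus $W_1(\alpha^m_{-1/5},\beta^m_{-1/5})\to0$. This contradicts \eqref{sep} and proves the claim.

Now let $x\in\mathcal R$, with corresponding map $u$. For rational matrices $B$ near $G(x)^{-1/2}$, the maps $Bu$ belong to $\mathcal U$ and have a common integer bound $L$. One of them satisfies $|G_\sigma(x)-\Id|\le\delta(L)$ for all $\sigma$ up to some rational $\sigma_0$. So $\mathcal R$ is covered by countably many sets on which the hypothesis of the claim on $G_\sigma$ holds.

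The Wasserstein spaces of the slices $\X_s$, $s\in J_0$, are separable. Therefore we can cut these sets into countably many pieces $E$ of $d^*$-diameter at most $\delta\sqrt{\sigma_0}$. On each piece, the claim gives the lower bound in (2). The upper bound holds because $u$ is uniformly Lipschitz on time slices and $u(x)=\int u\,d\nu_{x;s'}$.
\medskip

\noindent{\it Step 5. Absolute continuity.}

We may assume $k\ge1$. Fix $u\in\mathcal U$. For $\varphi\in C_c^\infty(\R^k)$ we have, on $M_i$,
\[
\det G^i\cdot(\p_a\varphi)(u^i)=\sum_b(\operatorname{adj}G^i)_{ab}\,\la\n(\varphi\circ u^i),\n u^i_b\ra.
\]
Let $h_i=\log K(x_i,0;\cdot,\cdot)$. Integration by parts gives
\be\label{BV}
\Big|\int(\p_a\varphi)(u^i)\det G^i\,d\mu^i_t\Big|\le C(n,L(u))\sup|\varphi|\int\big(|\n^2u^i|+|\n h_i|\big)\,d\mu^i_t.
\ee
The functions $e_i(t)=\int\tr G^i\,d\mu^i_t$ are bounded and monotone. So a subsequence converges pointwise to a monotone function $e$. Note that
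\[
0\le\int\tr(G^i_\sigma-G^i)\,d\mu^i_t\le e_i(t-\sigma)-e_i(t).
\]
Hence, if $t\in J$ is a point of continuity of $e$, the integral on the left of \eqref{BV} converges to $\int(\p_a\varphi)(u)\det G\,d\mu_t$.

By \eqref{boch}, Lemma \ref{lemint} and Fatou's lemma, the integral on the right has a finite lower limit for almost every $t$. For these times, the first derivatives of the measure $u_*(\det G\,\mu_t)$ are finite measures. So this measure has a density of bounded variation. As $\det G>0$ on $E$, the proof of (2) is complete.
\medskip

\noindent{\it Step 6. The noncollapsed case.}

If $k=n$, then \eqref{Nbound} bounds the entropy from below along our subsequence. If $k<n$, then \eqref{Nrep}, \eqref{upper} and \eqref{mono} give, for every small $\tau>0$,
\[
\liminf_{i\to\infty}\big(-\N_{x_i,0}(\tfrac12)\big)\ge\frac{n-k}2\log\frac1{4\tau}.
\]
So the entropy tends to $-\infty$ along the subsequence.

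The whole construction applies to any subsequence of the original sequence. By (1), it always produces the same $k$. This proves (4). \qed

\begin{thebibliography}{BRRT}

\bibitem[AT]{AT} L. Ambrosio and D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).

\bibitem[Ba1]{Ba1} R. H. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).

\bibitem[Ba2]{Ba2} R. H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[Ba3]{Ba3} R. H. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).

\bibitem[Ba4]{Ba4} R. H. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[BZ]{BZ} R. H. Bamler and Q. S. Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017).

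\bibitem[BBG]{BBG} P. B\'erard, G. Besson and S. Gallot, \emph{Embedding Riemannian manifolds by their heat kernel}, Geom. Funct. Anal. 4 (1994).

\bibitem[BRRT]{BRRT} M. Braun, C. Rigoni, C. Rose and D. Tewodrose, \emph{Doubling, Poincar\'e and Gromov-Hausdorff precompactness for tamed spaces}, arXiv:2610.11478.

\bibitem[BPS]{BPS} E. Bru\`e, E. Pasqualetto and D. Semola, \emph{Rectifiability of $RCD(K,N)$ spaces via $\delta$-splitting maps}, Ann. Fenn. Math. 46 (2021).

\bibitem[BS]{BS} E. Bru\`e and D. Semola, \emph{Constancy of the dimension for $RCD(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. 73 (2020).

\bibitem[Ca]{Ca} G. Carron, \emph{Geometric inequalities for manifolds with Ricci curvature in the Kato class}, Ann. Inst. Fourier 69 (2019).

\bibitem[CMT]{CMT} G. Carron, I. Mondello and D. Tewodrose, \emph{Kato meets Bakry-\'Emery}, arXiv:2305.07428.

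\bibitem[CC1]{CC1} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem[CC3]{CC3} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. III}, J. Differential Geom. 54 (2000).

\bibitem[CW]{CW} X. Chen and B. Wang, \emph{Space of Ricci flows (II), Part B: weak compactness of the flows}, J. Differential Geom. 116 (2020).

\bibitem[CN]{CN} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).

\bibitem[FL]{FL} H. Fang and Y. Li, \emph{On the structure of noncollapsed Ricci flow limit spaces}, preprint, 2025.

\bibitem[HN]{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).

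\bibitem[Hu]{Hu} S. Huang, \emph{Notes on Ricci flows with collapsing initial data (I): distance distortion}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[LY]{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem[Lo]{Lo} J. Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. 85 (2010).

\bibitem[MN]{MN} A. Mondino and A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem[Pe]{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Ro]{Ro} C. Rose, \emph{Li-Yau gradient estimate for compact manifolds with negative part of Ricci curvature in the Kato class}, Ann. Global Anal. Geom. 55 (2019).

\bibitem[Zh]{Zh} Q. S. Zhang, \emph{Some gradient estimates for the heat equation on domains and for an equation by Perelman}, Int. Math. Res. Not. (2006).

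\bibitem[ZZ]{ZZ} Q. S. Zhang and M. Zhu, \emph{Li-Yau gradient bounds on compact manifolds under nearly optimal curvature conditions}, J. Funct. Anal. 275 (2018); arXiv:1511.00791.

\end{thebibliography}

\end{document}
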